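# Every unital classifiable C\*-algebra has a principal HK-good model of dimension at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Deeley and Willett that every unital classifiable C\*-algebra has an HK-good groupoid model. Our model is untwisted and principal, and its unit space has covering dimension at most one. For Kirchberg algebras the unit space is the Cantor set.

## 1. Introduction

A unital C\*-algebra is *classifiable* if it is simple, separable, nuclear, $\mathcal Z$-stable and satisfies the UCT. Such an algebra is determined up to isomorphism by $K_0$, $[1]$, $K_1$, the trace simplex, and the pairing of traces with $K_0$ (see [CGSTW]).

Let $\mathcal G$ be an étale groupoid with compact unit space. Write $H_*(\mathcal G)$ for its Crainic–Moerdijk homology [CM] and $T(\mathcal G)$ for its invariant probability measures. Deeley and Willett [DW] construct a pairing $\langle\cdot,\cdot\rangle$ of $T(\mathcal G)$ with $H_0(\mathcal G)$, and extend it by zero to the other degrees. They call $\mathcal G$ *HK-good* if the canonical map $T(\mathcal G)\to T(C_r^*(\mathcal G))$ is an affine homeomorphism and there are isomorphisms
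$$K_0(C_r^*(\mathcal G))\cong\bigoplus_{n\text{ even}}H_n(\mathcal G),\qquad K_1(C_r^*(\mathcal G))\cong\bigoplus_{n\text{ odd}}H_n(\mathcal G)$$
preserving the class of the unit and the pairings. They conjecture that every unital classifiable algebra has an HK-good model [DW, Conjecture 0.5].

**Previous results.** Deeley and Willett prove HK-goodness for free $\mathbb Z$-actions on spheres, tori and spaces of dimension at most three, and for orbit-breaking models of Deeley, Putnam and Strung. Earlier cases come from [M1], [BDGW] and [Or]. Without the homological requirement, the best results I know are the following.

* Li [Li] gives twisted principal models of all stably finite classifiable algebras. His twist is trivial when $K_0$ is torsion-free, and his unit space is at most one-dimensional when $K_*$ is torsion-free.
* Ivanov and Raad [IR] remove the twist for all stably finite classifiable algebras. They realize torsion in $K_0$ by finite coverings of high-dimensional complexes.
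* Evington and Sibbel [ES] give principal models of all UCT Kirchberg algebras, with finite-dimensional unit space; see also [PG]. A Cantor unit space was known in special cases, such as $\mathcal O_n$ with $n<\infty$ [SW], [ES2].

We prove the conjecture in full, with the optimal dimension bound.

**Theorem.** *Let $A$ be a unital classifiable C\*-algebra. Then $A\cong C_r^*(\mathcal G)$ for an HK-good, principal, minimal, amenable, second countable, locally compact, Hausdorff, étale groupoid $\mathcal G$ with compact unit space. Moreover:*

1. *If $T(A)\neq\emptyset$, then $\dim\mathcal G^{(0)}\le1$, $H_0(\mathcal G)\cong K_0(A)$ and $H_{-1}(\mathcal G)\cong K_1(A)$.*
2. *If $T(A)=\emptyset$, that is, if $A$ is a Kirchberg algebra, then $\mathcal G^{(0)}$ is the Cantor set, $H_0(\mathcal G)\cong K_0(A)$ and $H_1(\mathcal G)\cong K_1(A)$.*

*In both cases all other homology groups vanish.*

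The bound in (1) cannot be lowered in general, since $\mathcal Z$ has no nontrivial projections. Apart from the conjecture, the theorem sharpens the unital cases of [Li], [IR] and [ES]: every unital classifiable algebra has an untwisted C\*-diagonal with spectrum of dimension at most one, and every unital UCT Kirchberg algebra has one with Cantor spectrum. Non-unital algebras are not treated here.

**Method and credit.** The main new ingredient for (1) is a one-dimensional principal groupoid, built from odometers, in which differences of clopen sets give the same torsion in $H_0$ and $K_0$ (§3). We insert it into an inductive limit scheme going back to Elliott [El] and used in [Li] and [IR]. In that scheme $K_0$ is presented inside a larger ordered group, and point evaluations are moved along paths to force simplicity.

For (2) we start from Katsura's models [Ka], [EP]. The idea of destroying isotropy by auxiliary dynamics comes from [SW] and [ES]. We use cycles of lengths $k$ and $k+1$ in an ample model of $\mathcal O_\infty$, which keeps the unit space totally disconnected.

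## 2. Two homology theories

Groupoids are second countable, locally compact, Hausdorff and étale. We use the basic theory in [Si], including the fact that $\mathcal G$ is amenable exactly when $C^*_r(\mathcal G)$ is nuclear. All groupoids below are amenable, so we write $C^*(\mathcal G)$ and $K_*(\mathcal G)=K_*(C^*(\mathcal G))$.

The letter $h$ stands for either $H$ or $K$; for $K$, degrees are read modulo 2. A compact open set $W\subseteq\mathcal G^{(0)}$ has a class $[W]\in h_0(\mathcal G)$. We write $M_S=S\times S$ for the pair groupoid on a discrete set $S$.

### A functorial chain complex

For a space $X$, let $\mathcal A^j_X$ be the sheafification of
$$U\mapsto\{\text{bounded Borel functions }U^{j+1}\to\mathbb Z\},$$
with the Alexander–Spanier differential. This complex resolves the constant sheaf $\mathbb Z$, since $f\mapsto f(x,\cdot)$ contracts the augmented stalk at $x$. Each $\mathcal A_X^j$ is c-soft, since sections can be multiplied by indicator functions of compact sets. It is therefore a Borel resolution in the sense of [DW, §2]. Compactly supported sections pull back along proper maps, and push forward along local homeomorphisms by summing over fibres.

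Thus $H_*(\mathcal G)$ is the homology of the total complex
$$\mathsf C_n(\mathcal G)=\bigoplus_{i-j=n}\Gamma_c(\mathcal G^{(i)};\mathcal A^j),$$
whose horizontal differential is the alternating sum of the push-forwards along the face maps. By [DW, Proposition 2.6], the pairing with $\mu\in T(\mathcal G)$ integrates the component with $i=j=0$.

The $i$-th column computes $H_c^*(\mathcal G^{(i)})$. If $\mathcal G'\subseteq\mathcal G$ is an open subgroupoid, the $i$-th column of $\mathsf C(\mathcal G)/\mathsf C(\mathcal G')$ computes $H_c^*(\mathcal G^{(i)}\setminus\mathcal G'^{(i)})$, by c-softness [Br].

We repeatedly use *column comparison*: a map of such double complexes that is a quasi-isomorphism on every column is a quasi-isomorphism of total complexes. This follows from the five lemma for the subcomplexes $i\le N$, by taking the union over $N$.

### Morphisms

A *morphism* $\phi=(\mathcal D,\pi):\mathcal G\to\mathcal H$ consists of an open subgroupoid $\mathcal D\subseteq\mathcal H$, called its domain, and a proper continuous homomorphism $\pi:\mathcal D\to\mathcal G$. We require that $\pi$ map each source fibre $\mathcal D_y$ bijectively onto $\mathcal G_{\pi(y)}$.

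The morphism is *unital* if $\mathcal D^{(0)}=\mathcal H^{(0)}$, and *injective* if $\pi$ is onto. Since $\mathcal D\cong\mathcal G\times_{\mathcal G^{(0)}}\mathcal D^{(0)}$, properness and surjectivity can be checked on units.

Morphisms compose as partially defined maps. Examples are the inclusion of an open subgroupoid and the restriction $\mathcal G\to\mathcal G|_Z$ to a closed invariant set. Morphisms with disjoint domains can be added. In particular, morphisms into $M_R$ and $M_{R'}$ have a direct sum into $M_{R\sqcup R'}$. A *homotopy* is a morphism $\mathcal G\to[0,1]\times\mathcal H$.

**Lemma 2.1.** *The following hold for $h=H$ and $h=K$.*

(a) *$h$ is a functor, additive on sums of morphisms, and $\phi_*[W]=[\pi^{-1}W]$. If $\phi$ is unital and the unit spaces are compact, then $\pi_*T(\mathcal H)\subseteq T(\mathcal G)$ and $\langle\mu,\phi_*x\rangle=\langle\pi_*\mu,x\rangle$.*

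(b) *An open invariant set $U$ with complement $Z$ gives an exact sequence*
$$\cdots\to h_n(\mathcal G|_U)\to h_n(\mathcal G)\to h_n(\mathcal G|_Z)\to h_{n-1}(\mathcal G|_U)\to\cdots.$$
*It is natural for morphisms $(\mathcal G,U)\to(\mathcal H,U')$ with $\pi^{-1}U\subseteq U'$.*

(c) *Homotopic morphisms induce the same map.*

(d) *We have $h_*((0,1]\times\mathcal G)=0$, and naturally $h_{n-1}((0,1)\times\mathcal G)\cong h_n(\mathcal G)$. Under this isomorphism the boundary map for $(0,1)\times\mathcal G\subseteq[0,1]\times\mathcal G$ is $(a_0,a_1)\mapsto a_0-a_1$, and reflection of the interval acts by $-1$.*

(e) *If $\mathcal G$ is ample, $H_*(\mathcal G)$ is the homology of $C_c(\mathcal G^{(\bullet)},\mathbb Z)$, and the inclusion of the reduction to a clopen set meeting every orbit is an $h$-isomorphism. In particular $h_*(M_S)$ is $\mathbb Z$ in degree $0$, generated by any point.*

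*Proof.* The map $f\mapsto f\circ\pi$, followed by extension by zero, defines a \*-homomorphism $C^*(\mathcal G)\to C^*(\mathcal H)$. So (a)–(c) and (e) are standard for $K$. We prove them for $H$.

(a) Use the same formula on chains. By fibrewise bijectivity, $\pi$ maps the fibres of each face map of $\mathcal D$ bijectively onto the corresponding fibres for $\mathcal G$. Hence the formula defines a chain map. Preimages of open bisections are open bisections, so $\pi_*$ preserves invariance of measures. The remaining assertions are immediate from the formula.

(b) Restriction $\mathsf C(\mathcal G)/\mathsf C(\mathcal G|_U)\to\mathsf C(\mathcal G|_Z)$ is a natural quasi-isomorphism, by column comparison.

(c) Pull-back $\mathsf C(\mathcal G)\to\mathsf C([0,1]\times\mathcal G)$ is a quasi-isomorphism, by column comparison. Every evaluation is a left inverse of it.

(e) Column comparison gives the first assertion. The second is [M1, Theorem 3.6].

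Finally, (d) follows from (b) and (c) in both theories. They identify $h_{n-1}((0,1)\times\mathcal G)$ with the cokernel of the diagonal $h_n(\mathcal G)\to h_n(\mathcal G)^2$. ∎

### Limits

Let $(\mathcal D_n,\pi_n):\mathcal G_n\to\mathcal G_{n+1}$ be injective morphisms. Let $\mathcal D_{nk}\subseteq\mathcal G_k$ be the domain of the composite $\mathcal G_n\to\mathcal G_k$. Put $\mathcal U_n=\varprojlim_k\mathcal D_{nk}$, an inverse limit along proper surjections. Then $\mathcal U_n$ is an open subgroupoid of $\mathcal U_{n+1}$.

The *limit* is $\mathcal G=\bigcup_n\mathcal U_n$. Its arrows are sequences $(g_k)$, defined for large $k$, with $\pi_k(g_{k+1})=g_k$. The projections $\mathcal U_n\to\mathcal G_n$ define injective morphisms $\mathcal G_n\to\mathcal G$. This construction is due to Barlak and Li [BL], [Li].

**Lemma 2.2.** *If the $\mathcal G_n$ are amenable, then so is $\mathcal G$, and*
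$$C^*(\mathcal G)=\varinjlim C^*(\mathcal G_n),\qquad h_*(\mathcal G)=\varinjlim h_*(\mathcal G_n).$$
*If the unit spaces are compact and the morphisms unital, then $\mathcal G^{(0)}=\varprojlim\mathcal G_n^{(0)}$ and $T(\mathcal G)=\varprojlim T(\mathcal G_n)$.*

*Proof.* A regular representation of $\mathcal G$ restricts on $C_c(\mathcal G_n)$ to a sum of regular representations and zero, and every regular representation of $\mathcal G_n$ occurs in this way. So $C_r^*(\mathcal G_n)$ embeds in $C_r^*(\mathcal G)$. The union is dense, by the Stone–Weierstrass theorem on bisections. This gives nuclearity, amenability, and the assertion for $K$.

Compactly supported cohomology is continuous under increasing open unions and under inverse limits along proper maps [Br]. Hence
$$H_c^*(\mathcal G^{(i)})=\varinjlim_n\varinjlim_{k\ge n}H_c^*(\mathcal D_{nk}^{(i)})=\varinjlim_kH_c^*(\mathcal G_k^{(i)}).$$
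Column comparison gives the assertion for $H$.

A coherent sequence of invariant measures defines a measure on $\mathcal G^{(0)}$. The associated state is tracial on each $C^*(\mathcal G_n)$, hence on $C^*(\mathcal G)$. So this measure is invariant. ∎

## 3. A one-dimensional groupoid carrying torsion

For a prime $p$ put $q=p+1$ and $\mathbb Z_q=\varprojlim\mathbb Z/q^k$. Let
$$Y_p=\mathbb Z_q\sqcup\bigsqcup_{k\ge1}\mathbb Z/q^k,$$
topologized as the vertices of a tree together with its boundary. Points of finite level $k$ are isolated. A basic neighbourhood of $y\in\mathbb Z_q$ consists of all points of level at least $k$, including level $\infty$, that are congruent to $y$ modulo $q^k$. The space $Y_p$ is compact and totally disconnected.

The group $\mathbb Z$ acts by addition. A nonzero integer fixes only finitely many points, all isolated. So the groupoid of germs $\mathcal Y_p$ is the orbit equivalence relation, and it is Hausdorff. Its finite orbits are dense, and its reduction to $\mathbb Z_q$ is the odometer $\mathbb Z\ltimes\mathbb Z_q$.

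For each finite abelian group $I$ fix a decomposition $I=\bigoplus_{j\in J}\mathbb Z/m_j$, where $m_j>1$ is a power of a prime $p_j$. Put $q_j=p_j+1$. Form the cone
$$\mathcal C=\{*\}\sqcup\bigsqcup_{j\in J}(0,1]\times\mathcal Y_{p_j}.$$
Here $*$ is a unit forming an orbit by itself. Its basic neighbourhoods consist of $*$ and all *units* with first coordinate less than a given positive number.

Let $S$ be a nonempty finite set and $\ell=(\ell_j):S\to I$ a map, called a *labelling*. Put
$$\mathcal B=\mathcal C\times M_S,\qquad Z_j=\{1\}\times\mathbb Z_{q_j}\times S,\qquad Z=\bigsqcup_jZ_j,\qquad P_s=\mathcal C^{(0)}\times\{s\}.$$
The set $Z$ is closed and invariant. Define $\mathcal T=\mathcal T(I,S,\ell)\subseteq\mathcal B$ by keeping all arrows outside $\mathcal B|_Z$, and keeping over $Z_j$ exactly the arrows
$$\bigl(1,(y+n,y),(s,s')\bigr)\quad\text{with}\quad n\equiv\ell_j(s)-\ell_j(s')\pmod{m_j}.\tag{3.1}$$
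These form the kernel of a continuous cocycle $\mathcal B|_{Z_j}\to\mathbb Z/m_j$. So $\mathcal T$ is an open subgroupoid containing all units. It is principal, and its unit space is compact of dimension at most one.

Any two sets $P_s$, $P_{s'}$ are joined by a Borel bisection of $\mathcal T$: use $n=0$ off $Z$, and a solution of (3.1) on $Z_j$. Thus every orbit meets every $P_s$, and an invariant measure gives all the $P_s$ the same mass.

The algebra $C^*(\mathcal T)$ has a three-step ideal filtration. Its subquotients are:

* a direct sum of matrix algebras over $C_0(0,1]$;
* a direct sum of matrix algebras over suspensions of Bunce–Deddens algebras;
* the direct sum of $C^*(M_S)$ and the algebras $C^*(\mathcal T|_{Z_j})$, which are Morita equivalent to Bunce–Deddens algebras by the next proof.

So $\mathcal T$ is amenable. By the permanence properties in [WZ], the nuclear dimension of $C^*(\mathcal T)$ is bounded by an absolute constant.

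Call $\ell$ *generating* if $\ell(S)$ contains $0$ and generates $I$.

**Proposition 3.1.** *If $\ell$ is generating, then for $h=H,K$ we have $h_n(\mathcal T)=0$ for $n\ne0$, and there is an isomorphism*
$$h_0(\mathcal T)\cong\mathbb Z\oplus I,\qquad [P_s]\mapsto(1,\ell(s)).$$

*Proof.* By Lemma 2.1(b) and (d), restriction to $\{*\}\times S$ shows that $h_*(\mathcal B)$ is $\mathbb Z$ in degree $0$, with $[P_s]=1$.

Fix $s_0$ with $\ell(s_0)=0$. The clopen subset $Z_j\cap P_{s_0}$ of $Z_j$ meets every orbit of $\mathcal T|_{Z_j}$. Reducing to it turns $\mathcal T|_{Z_j}\subseteq\mathcal B|_{Z_j}$ into
$$m_j\mathbb Z\ltimes\mathbb Z_{q_j}\subseteq\mathbb Z\ltimes\mathbb Z_{q_j}.$$
These two groupoids are isomorphic through multiplication by $m_j$, which is invertible in $\mathbb Z_{q_j}$ and preserves Haar measure.

For the odometer, Haar measure identifies $h_0$ with $\mathbb Z[1/q_j]$, the group $h_1\cong\mathbb Z$ is generated by the bisection "add 1", and the other groups vanish. This follows from the Pimsner–Voiculescu sequence and its analogue [DW, Proposition 4.1]. Hence $\mathcal T|_Z\subseteq\mathcal B|_Z$ induces an isomorphism on $h_0$. On $h_1=\mathbb Z^J$ it induces $\operatorname{diag}(m_j)$, which is injective with cokernel $I$.

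We show in each theory that $h_n(\mathcal T)=0$ for $n\ne0$, and that there is an exact sequence
$$0\to I\xrightarrow{\partial}h_0(\mathcal T)\to h_0(\mathcal B)=\mathbb Z\to0\quad\text{with}\quad\partial\ell(s)=[P_s]-[P_{s_0}].\tag{3.2}$$
Splitting it by $[P_{s_0}]$ then proves the proposition.

Fix $s$. Let $B=\mathcal C^{(0)}\times\{(s,s_0)\}$, a compact open bisection of $\mathcal B$ from $P_{s_0}$ to $P_s$. Let $U\subseteq\mathcal B|_Z$ be the bisection with source and range $Z\cap P_{s_0}$ which on $Z_j$ adds an integer representing $\ell_j(s)$. Then $[U]\in h_1(\mathcal B|_Z)$ maps to $\ell(s)\in I$, and (3.1) gives
$$(B|_Z)\,U\subseteq\mathcal T|_Z.\tag{3.3}$$

*Homology.* The spaces $\mathcal B^{(i)}\setminus\mathcal T^{(i)}$ lie over $Z$. By column comparison, the map
$$\mathsf C(\mathcal B)/\mathsf C(\mathcal T)\to\mathsf C(\mathcal B|_Z)/\mathsf C(\mathcal T|_Z)$$
is a quasi-isomorphism. Its target has homology $I$ in degree $1$ and zero otherwise. The long exact sequence of $\mathcal T\subseteq\mathcal B$ now gives the vanishing statement and the sequence in (3.2).

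The chain $1_B$ has boundary $1_{P_{s_0}}-1_{P_s}$, so it is a relative cycle. In $\mathsf C(\mathcal B|_Z)$, the chain $1_{B|_Z}+1_U-1_{(B|_Z)U}$ is the boundary of the indicator function of the composable pairs in $B|_Z\times U$. By (3.3), the relative class of $1_B$ is therefore $-\ell(s)$. This gives the formula in (3.2).

*K-theory.* The groupoids $\mathcal T$ and $\mathcal B$ agree off $Z$, so
$$C^*(\mathcal T)=\{b\in C^*(\mathcal B):b|_Z\in C^*(\mathcal T|_Z)\}.$$
The Mayer–Vietoris sequence [Bl, §21.2] gives $K_1(\mathcal T)=0$ and the sequence in (3.2).

Write $e=1_{P_{s_0}}$, and lift $1_U\oplus1_U^*$ to a unitary $w\in M_2(eC^*(\mathcal B)e)$. With a suitable overall choice of sign, the boundary map is given by the index formula
$$\partial\ell(s)=[w^*(e\oplus0)w]-[e].$$
By (3.3), the element $x=(1_B\oplus0)w$ belongs to $M_2(C^*(\mathcal T))$. It satisfies $x^*x=w^*(e\oplus0)w$ and $xx^*=1_{P_s}\oplus0$. This proves (3.2). ∎

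We need two kinds of morphisms into these groupoids. First, if a finite set $R$ carries a constant label $z\in I$, then the projection $\mathcal C^{(0)}\times M_R\to M_R$ defines a unital *constant morphism* $M_R\to\mathcal T(I,R,z)$. The second kind is given by the next lemma.

**Lemma 3.2.** *Let $I\subseteq I'$ be finite abelian groups. For $j\in J$, let $\iota_j:I\to I'$ be the projection onto $\mathbb Z/m_j$ followed by the inclusion. There is a unital morphism*
$$\tau_j=(\mathcal D,\pi):\mathcal T(I,S,\ell)\to\mathcal T(I',S,\iota_j\ell)$$
*such that $\pi$ preserves the $S$-coordinates, is the identity on $\{*\}\times M_S$, and has the whole $j$-th cone in its image.*

*Proof.* Write $I'=\bigoplus_{j'}\mathbb Z/m_{j'}$. We define $\pi$ over each cone $j'$ of the target.

Suppose $p_{j'}\neq p_j$. Then the $j'$-th coordinate of $\iota_j$ vanishes. Take as domain the product of the units of this cone with $M_S$, and collapse it to $\{*\}\times M_S$.

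Suppose $p_{j'}=p_j$. Choose an integer $a$ coprime to $q_j$ that represents the $j'$-th coordinate of the generator $1\in\mathbb Z/m_j\subseteq I'$. Then $m_{j'}$ divides $am_j$. The map $(y+n,y)\mapsto(ay+an,ay)$ is an open embedding $\mathcal Y_{p_j}\to\mathcal Y_{p_j}$, bijective on units. It carries condition (3.1) for $(j,\ell)$ into condition (3.1) for $(j',\iota_j\ell)$. It therefore embeds the part of $\mathcal T(I,S,\ell)$ over cone $j$ as an open subgroupoid of the part of the target over cone $j'$. Let $\pi$ be its inverse.

These maps preserve or collapse the cone parameter, so they fit together continuously at $\{*\}\times M_S$. ∎

## 4. Blocks and the inductive step

For morphisms into finite pair groupoids, $\cong$ means equality after a bijection of the underlying finite sets. A *block* is built from the following data.

* A finite set $V$ of vertices with a distinguished element $o$, and nonempty finite sets $S_v$. Put $\sigma=(|S_v|)_v\in\mathbb Z^V$.
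* A finite abelian group $I$ and a generating labelling $\ell:S_o\to I$. Put
$$\mathcal F=\mathcal T(I,S_o,\ell)\sqcup\bigsqcup_{v\ne o}M_{S_v}.$$
The *vertex orbits* are $\{*\}\times S_o$ and the sets $S_v$ for $v\ne o$. Let $\rho_v:\mathcal F\to M_{S_v}$ be restriction to the $v$-th vertex orbit, and let $\mathfrak m_v$ be the uniform probability measure on it. For a vector $k=(k_v)$ of nonnegative integers put $\rho^k=\bigoplus_v\rho_v^{\oplus k_v}$.
* A finite set $E$ of edges, nonempty finite sets $R_e$, nonnegative integer $E\times V$ matrices $b_0,b_1$, and unital morphisms $\beta_{e,i}=(\mathcal D_{e,i},\pi_{e,i}):\mathcal F\to M_{R_e}$ with $\beta_{e,i}\cong\rho^{b_i(e,\cdot)}$ for $i=0,1$. Put $\delta=b_0-b_1$.

Consider the open subgroupoids
$$\mathcal E_e=(\{0\}\times\mathcal D_{e,0})\cup((0,1)\times M_{R_e})\cup(\{1\}\times\mathcal D_{e,1})\subseteq[0,1]\times M_{R_e}.$$
The block $\mathcal M$ is the quotient of $\mathcal F\sqcup\bigsqcup_e\mathcal E_e$ by $(i,d)\sim\pi_{e,i}(d)$.

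As a space, $\mathcal M$ is $\mathcal F$ with finitely many closed, half-open or open intervals attached at their endpoints. By fibrewise bijectivity, the source map matches the ends attached to an arrow of $\mathcal F$ with the ends attached to its source. So $\mathcal M$ is étale. Multiplication is continuous because the quotient map is proper and composable pairs lift.

The groupoid $\mathcal M$ is principal, and its unit space is compact of dimension at most one. It consists of the closed invariant part $\mathcal F$ and the open edges $(0,1)\times M_{R_e}$. Thus it is amenable, and the nuclear dimension of $C^*(\mathcal M)$ is bounded by an absolute constant.

We regard $\rho_v$ also as a morphism on $\mathcal M$. The map $\mathcal E_e\to\mathcal M$ defines a homotopy $\rho_e(t):\mathcal M\to M_{R_e}$ with $\rho_e(i)\cong\rho^{b_i(e,\cdot)}$ for $i=0,1$.

By Proposition 3.1, $h_*(\mathcal F)$ is $\mathbb Z^V\oplus I$ in degree $0$. It is generated by the classes $[P_s]=(\mathbf e_v,\ell(s))$ for $s\in S_v$, where we set $P_s=\{s\}$ and $\ell(s)=0$ if $v\ne o$. Checking on these generators gives $(\rho_v)_*(x,z)=x_v$.

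Apply Lemma 2.1(b) to the open edges. By naturality for the morphisms $\rho_e(\cdot)$ and Lemma 2.1(d), the boundary map is $(x,z)\mapsto\delta x$. Hence, in both theories,
$$h_0(\mathcal M)=\ker\delta\oplus I,\qquad h_{-1}(\mathcal M)=\operatorname{coker}\delta,\qquad\langle\mathfrak m_v,(x,z)\rangle=x_v/\sigma_v,\tag{4.1}$$
and the other homology groups vanish.

Below, norms of measures are total variation norms.

**Proposition 4.1.** *Let $\mathcal M$ be a block, let $0<\varepsilon\le1$, and let $W_1,\dots,W_l\subseteq\mathcal M^{(0)}$ be nonempty open sets. There is $N_0$ with the following property. Suppose we are given:*

* *a finite pointed set $(V',o')$ and an integer matrix $\psi:\mathbb Z^V\to\mathbb Z^{V'}$ with all entries at least $N_0$;*
* *a finite set $E'$ and homomorphisms $\delta':\mathbb Z^{V'}\to\mathbb Z^{E'}$ and $\chi:\mathbb Z^E\to\mathbb Z^{E'}$, with $\chi$ injective and $\delta'\psi=\chi\delta$;*
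* *a finite abelian group $I'\supseteq I$, a homomorphism $\kappa:\mathbb Z^V\to I'$ and an element $y\in I'$, with $I'=I+\operatorname{im}\kappa+\mathbb Zy$.*

*Then there are a block $\mathcal M'$ with data $V',E',I',\delta'$ and $\sigma'=\psi\sigma$, and a unital injective morphism $\Phi=(\mathcal D,\pi):\mathcal M\to\mathcal M'$, such that:*

(i) *in both theories, $\Phi_*(x,z)=(\psi x,\kappa x+z)$ on $h_0$, and $\Phi_*$ is induced by $\chi$ on $h_{-1}$;*

(ii) *the image under $\pi$ of every orbit of $\mathcal M'$ meets every $W_i$;*

(iii) *for every $\mu\in T(\mathcal M')$, the measure $\pi_*\mu$ gives mass at least $1-\varepsilon$ to the union of the vertex orbits;*

(iv) *$\bigl\|\pi_*\mathfrak m_{v'}-\sum_v(\psi_{v'v}\sigma_v/\sigma'_{v'})\,\mathfrak m_v\bigr\|\le\varepsilon$ for every $v'\in V'$.*

*Proof.* **Step 1: a path of finite orbits.** The finite orbits of $\mathcal M$ are dense. Restriction to any one of them is homotopic, through unital morphisms, to some $\rho^k$. For an orbit on an open edge, use $\rho_e(t)$. For an orbit $\{t\}\times\mathbb Z/q_j^n\times S_o$ in a cone, let $t$ decrease to $0$. At $0$ the domain retains only the arrows that are units in the $\mathbb Z/q_j^n$-coordinate, and we obtain $q_j^n$ copies of $\rho_o$.

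Taking a direct sum gives a homotopy $\theta(r)$ of unital morphisms into a finite pair groupoid such that $\theta(0)\cong\rho^k$, and $\theta(1)$ is a sum of restrictions to orbits that together meet every $W_i$. Put
$$c=\max_vk_v+|J|+4,\qquad\text{and choose }N_0>2c/\varepsilon.$$

**Step 2: the vertices.** We define $\mathcal F'$ and a homotopy $\Psi_r:\mathcal M\to\mathcal F'$ satisfying
$$\rho_{v'}\Psi_r\cong\theta(r)\oplus\rho^{\psi(v',\cdot)-k}\qquad(v'\in V'),\tag{4.2}$$
with bijections independent of $r$. Let $S_{v'}$ be the finite set underlying the right side. For $v'\ne o'$, take (4.2) as the definition of that component of $\Psi_r$.

For $v'=o'$, label the summands of (4.2) as follows.

* For each $j\in J$, give one copy of $\rho_o$ the labelling $\iota_j\ell$, and replace that copy by $\tau_j$.
* For each $v\in V$, give one further copy of $\rho_v$ the constant label $\kappa(\mathbf e_v)$.
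* Give two further copies of $\rho_o$ the constant labels $y$ and $-y$.
* Give all remaining summands, including $\theta(r)$, the constant label $0$.

There are enough copies by the choice of $c$. The resulting labelling $\ell':S_{o'}\to I'$ is generating. Compose each constantly labelled summand with the constant morphism. The summands now map into disjoint open subgroupoids of $\mathcal T(I',S_{o'},\ell')$, and their sum is the $o'$-component of $\Psi_r$. Lemma 3.2 gives (4.2).

The morphism $\Psi_0$ factors through $\mathcal F$. For $s\in S_v$, the preimage of $P_s$ under it consists of $\psi_{v'v}$ sets $P_{s'}$ at each vertex $v'$. Their labels add up to
$$\kappa(\mathbf e_v)+\sum_j\iota_j\ell(s)=\kappa(\mathbf e_v)+\ell(s).$$
Since the classes $[P_s]$ generate, the induced map $h_0(\mathcal F)\to h_0(\mathcal F')$ is
$$(x,z)\mapsto(\psi x,\kappa x+z).\tag{4.3}$$

**Step 3: the edges.** Fix $e'\in E'$. In this step $\delta'$, $b_i'$ and $\chi$ denote the $e'$-th rows. Write $\chi=\chi^+-\chi^-$, with all entries of $\chi^\pm$ positive integers. For a large integer $N$, define entrywise
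$$b_0'=\max(\delta',0)+N,\qquad b_1'=\max(-\delta',0)+N.$$
Let $a_i$ be the sum of the entries of $b_i'$. Since $\delta'\psi=\chi\delta$, we may define
$$\begin{aligned}\gamma&=b_0'\psi-\chi^+b_0-\chi^-b_1-(a_0+a_1)k\\&=b_1'\psi-\chi^+b_1-\chi^-b_0-(a_0+a_1)k.\end{aligned}$$
As $N\to\infty$,
$$(b_0'\psi)_v=N\sum_{v'}\psi_{v'v}+O(1),\qquad\gamma_v=N\sum_{v'}(\psi_{v'v}-2k_v)+O(1).$$
Since $2k_v<\varepsilon\psi_{v'v}$, we can fix $N$ so that $\gamma\ge(1-\varepsilon)b_0'\psi\ge0$ entrywise.

For $r,t\in[0,1]$ put
$$\begin{aligned}\eta(r,t)={}&\bigoplus_{e\in E}\Bigl(\rho_e(t)^{\oplus\chi_e^+}\oplus\rho_e(1-t)^{\oplus\chi_e^-}\Bigr)\\&\oplus\theta\bigl(r\min(1,2-2t)\bigr)^{\oplus a_0}\oplus\theta\bigl(r\min(1,2t)\bigr)^{\oplus a_1}\oplus\rho^\gamma.\end{aligned}$$
Let $R_{e'}$ be the underlying finite set. By the definition of $\gamma$ and (4.2), for $i=0,1$ we have
$$\eta(r,i)\cong\theta(r)^{\oplus a_i}\oplus\rho^{b_i'\psi-a_ik}\cong\rho^{b_i'}\,\Psi_r,$$
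with bijections independent of $r$. Use these bijections to *define* $\beta_{e',i}\cong\rho^{b_i'}$, so that $\eta(r,i)=\beta_{e',i}\Psi_r$ exactly. Doing this for every $e'$ defines $\mathcal M'$.

These equalities say that the domains of $\Psi$ and of the $\eta$'s form a saturated open subset of $[0,1]\times(\mathcal F'\sqcup\bigsqcup\mathcal E_{e'})$, and that their maps to $\mathcal M$ respect the identifications. They therefore glue to a homotopy of unital morphisms $\Phi_r:\mathcal M\to\mathcal M'$. Put $\Phi=\Phi_1$.

**Step 4: verification.** The image of $\pi$ contains the vertex orbits because of the summands $\rho_v$, and the cones because of the $\tau_j$. It contains the open edges because of the $\rho_e(t)$; here $E'\ne\emptyset$ whenever $E\ne\emptyset$, as $\chi$ is injective. So $\Phi$ is injective.

For (i) we may replace $\Phi$ by $\Phi_0$, which induces a map between the exact sequences used in (4.1). On $h_0(\mathcal F)$ it is (4.3). From the open edge $e$ to the open edge $e'$ it is a sum of $\chi^+_{e'e}$ corner inclusions and $\chi^-_{e'e}$ reflected corner inclusions. By Lemma 2.1 it induces $\chi$.

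For (ii) and (iii), partition the unit space of $\mathcal M'$ into the invariant Borel sets $\mathcal C'^{(0)}\times S_{o'}$, $S_{v'}$ for $v'\ne o'$, and $(0,1)\times R_{e'}$. Each is divided into slices indexed by its finite set. An orbit in such a set meets all its slices, and an invariant measure gives them equal mass.

The morphism $\theta(1)$ is a summand at every vertex, and a summand of $\eta(1,t)$ for every $t$. This gives (ii).

Slices belonging to constant summands $\rho_v$ are mapped into vertex orbits. At a vertex $v'$ their proportion is at least $\sum_v(\psi_{v'v}-c)\sigma_v/\sigma'_{v'}$. On an edge it is at least $\gamma\sigma/(b_0'\psi\sigma)$. Both numbers are at least $1-\varepsilon$, which gives (iii).

Finally, by (4.2) the two measures in (iv) differ by moving $k\sigma=\sum_vk_v\sigma_v$ atoms, each of mass $1/\sigma'_{v'}$. Their distance is at most $2c/N_0<\varepsilon$. ∎

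## 5. Proof of the theorem when $T(A)\neq\emptyset$

### Presenting the invariant

The space $\Delta=T(A)$ is a metrizable Choquet simplex. Choose a countable dense subgroup $D\subseteq\operatorname{Aff}\Delta$. Choose countable free abelian groups $F_1\subseteq F_0$ with $F_0/F_1\cong K_1(A)$. Put
$$\Gamma=K_0(A)\oplus D\oplus F_1,\qquad L=D\oplus F_0,\qquad u=([1],0,0).$$
Define $\delta:\Gamma\to L$ and $\lambda:\Gamma\to\operatorname{Aff}\Delta$ by
$$\delta(g,d,f)=(d,f),\qquad\lambda(g,d,f)=\langle\,\cdot\,,g\rangle+d.$$
Then $\ker\delta=K_0(A)$ and $\operatorname{coker}\delta\cong K_1(A)$. Both maps vanish on the torsion subgroup $I_\infty$ of $\Gamma$.

Order $\bar\Gamma=\Gamma/I_\infty$ by declaring a nonzero element $x$ positive when $\lambda(x)$ is strictly positive. The group $\bar\Gamma$ is countable and torsion-free, $\lambda$ has dense range, and $\lambda(u)=1$. By the Effros–Handelman–Shen theory [Ef, Chapters 3–4], $\bar\Gamma$ is therefore a noncyclic simple dimension group, and $\lambda$ identifies its state space with $\Delta$.

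Consequently $\bar\Gamma$ is the ordered limit of a sequence $\mathbb Z\to\mathbb Z^{d_1}\to\mathbb Z^{d_2}\to\cdots$ in which $1$ represents $u$ and all matrix entries are at least $2$. Starting at any level, we can make all entries of the next matrix as large as we wish by skipping levels.

### The induction

Enumerate $I_\infty=\{y_0,y_1,\dots\}$ and $L=\{l_0,l_1,\dots\}$, with repetitions allowed. We construct blocks $\mathcal M_n$, with data $V_n,E_n,I_n,\delta_n$, such that:

* $\mathbb Z^{V_n}$ is a level of the above sequence, and $\xi_n:\mathbb Z^{V_n}\to\Gamma$ lifts its map to $\bar\Gamma$;
* $I_n$ is a finite subgroup of $I_\infty$;
* $E_n$ is a basis of a finitely generated subgroup $L_n\subseteq L$ containing the image of $\delta\xi_n$, and $\delta_n=\delta\xi_n$.

Start with $\mathcal M_0$ a point, $\xi_0(1)=u$, $I_0=0$ and $L_0=0$.

Given $\mathcal M_n$, fix a countable base $(W_{n,i})_i$ of nonempty open subsets of its unit space. Apply Proposition 4.1 with $\varepsilon=2^{-n}$ to the preimages in $\mathcal M_n^{(0)}$ of the sets $W_{m,i}$ with $m,i\le n$. These preimages are nonempty because the earlier morphisms are injective.

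Choose a later level $\mathbb Z^{V_{n+1}}$, with any distinguished vertex, so that all entries of the connecting matrix $\psi_n$ are at least $N_0$. Choose a lift $\xi_{n+1}$, and put
$$\kappa_n=\xi_n-\xi_{n+1}\psi_n,\qquad I_{n+1}=I_n+\operatorname{im}\kappa_n+\mathbb Zy_n,\qquad L_{n+1}=L_n+\operatorname{im}(\delta\xi_{n+1})+\mathbb Zl_n.$$
The map $\kappa_n$ takes values in $I_\infty$, so $I_{n+1}$ is finite. The group $L_{n+1}$ is free because $L$ is torsion-free. If $\chi_n:L_n\to L_{n+1}$ is the inclusion, then $\delta_{n+1}\psi_n=\chi_n\delta_n$. Proposition 4.1 now supplies $\mathcal M_{n+1}$ and $\Phi_n=(\mathcal D_n,\pi_n)$.

Let $\mathcal G$ be the limit. It is principal and amenable. Its unit space is an inverse limit of compact metrizable spaces of dimension at most one, so it has dimension at most one. The projection to $\mathcal M_n^{(0)}$ of any orbit contains an orbit of $\mathcal M_n$, by fibrewise bijectivity. Hence (ii) shows that $\mathcal G$ is minimal.

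### Homology and K-theory

The maps $\mathbb Z^{V_n}\oplus I_n\to\Gamma$, $(x,z)\mapsto\xi_nx+z$, are compatible with the connecting maps $(x,z)\mapsto(\psi_nx,\kappa_nx+z)$. They identify the limit with $\Gamma$, by the five lemma, since $\bigcup I_n=I_\infty$ and $\varinjlim\mathbb Z^{V_n}=\bar\Gamma$. Also $\bigcup L_n=L$.

By (4.1), property (i), Lemma 2.2 and exactness of direct limits, we get in both theories
$$h_0(\mathcal G)\cong\ker\delta=K_0(A),\qquad h_{-1}(\mathcal G)\cong\operatorname{coker}\delta\cong K_1(A).\tag{5.1}$$
All other homology groups vanish. The class of the unit comes from $\mathcal M_0$, so it corresponds to $u$.

### Invariant measures

Let $\Sigma_n\subseteq T(\mathcal M_n)$ be the convex hull of the measures $\mathfrak m_v$. Identify it with the state space of $\mathbb Z^{V_n}$ through $\mathfrak m_v(x)=x_v/\sigma_v$. Let $g_n:\Sigma_{n+1}\to\Sigma_n$ be dual to $\psi_n$, so that $\Delta=\varprojlim(\Sigma_n,g_n)$. Let $f_n=(\pi_n)_*$, so that $T(\mathcal G)=\varprojlim(T(\mathcal M_n),f_n)$.

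Both $f_n$ and $g_n$ are norm contractions, and (iv) gives
$$\|f_n\omega-g_n\omega\|\le2^{-n}\qquad(\omega\in\Sigma_{n+1}).$$
For $\omega=(\omega_k)\in\Delta$ define
$$\Lambda(\omega)_n=\lim_{k\to\infty}f_n\cdots f_{k-1}\omega_k.$$
The limit exists in norm, uniformly in $\omega$. Thus $\Lambda:\Delta\to T(\mathcal G)$ is continuous and affine, and
$$\|\Lambda(\omega)_n-\omega_n\|\le2^{1-n}.\tag{5.2}$$

If $\Lambda(\omega)=\Lambda(\omega')$, then $\|\omega_n-\omega_n'\|\le\|\omega_k-\omega_k'\|\le2^{2-k}$ for all $k\ge n$. So $\Lambda$ is injective.

Let $\mu=(\mu_n)\in T(\mathcal G)$. The measure $\mu_n$ is uniform on each vertex orbit, so (iii) gives $\nu_n\in\Sigma_n$ with $\|\nu_n-\mu_n\|\le2^{1-n}$. Then $\|g_n\nu_{n+1}-\nu_n\|\le2^{2-n}$. Hence $\omega_n=\lim_kg_n\cdots g_{k-1}\nu_k$ defines a point $\omega\in\Delta$ with $\|\omega_n-\nu_n\|\le2^{3-n}$. By (5.2), $\|\Lambda(\omega)_k-\mu_k\|\to0$. Since the $f_n$ are contractions, $\Lambda(\omega)=\mu$. So $\Lambda$ is an affine homeomorphism.

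Let $g\in K_0(A)$ correspond under (5.1) to the elements $(x_k,z_k)\in h_0(\mathcal M_k)$, $k\ge n$. In either theory, pairing with a fixed class is integration of a bounded Borel function, so it is norm continuous in the measure. Lemma 2.1(a) and (4.1) give
$$\langle\Lambda(\omega),g\rangle=\lim_k\langle\omega_k,(x_k,z_k)\rangle=\lim_k\omega_k(x_k)=\lambda(g)(\omega).\tag{5.3}$$
The right side is the pairing of $g$ with the trace $\omega$ of $A$.

### Conclusion

Since $\mathcal G$ is principal, $T(\mathcal G)\to T(C^*(\mathcal G))$ is an affine homeomorphism [DW, Lemma 2.8]. Equations (5.1) and (5.3) hold for $H$ and for $K$ with the same map $\Lambda$. Therefore $\mathcal G$ is HK-good, and $C^*(\mathcal G)$ has the same invariant as $A$.

The algebra $C^*(\mathcal G)$ is unital, separable and nuclear. It is simple because $\mathcal G$ is minimal and principal, and it satisfies the UCT because $\mathcal G$ is amenable [Tu]. It is infinite-dimensional because the sizes of the vertex orbits tend to infinity. It has finite nuclear dimension by the uniform bound for blocks [WZ], so it is $\mathcal Z$-stable [Wi]. The classification theorem gives $C^*(\mathcal G)\cong A$. This proves part (1). ∎

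## 6. Proof of the theorem when $T(A)=\emptyset$

Let $G_0,G_1$ be countable abelian groups and let $u\in G_0$. Call a minimal amenable ample groupoid $\mathcal G$ with compact unit space *admissible* for $(G_0,u,G_1)$ if:

* $C^*(\mathcal G)$ is a Kirchberg algebra;
* $(h_0(\mathcal G),[1],h_1(\mathcal G))\cong(G_0,u,G_1)$ for $h=H,K$, and $H_n(\mathcal G)=0$ for $n\ne0,1$;
* some continuous homomorphism $c:\mathcal G\to\mathbb Z^d$ is nonzero on every isotropy arrow that is not a unit.

The next lemma adapts the constructions and computations of Katsura [Ka] and Ortega [Or]. We include a proof because we need the cocycle condition and the class of the unit.

**Lemma 6.1.** *Every triple $(G_0,u,G_1)$ has an admissible groupoid.*

*Proof.* **Matrices.** Choose injective endomorphisms $T_0,T_1$ of $\mathbb Z^{(\mathbb N)}$ with cokernels $G_0,G_1$. Regard them as row-finite matrices acting on row vectors. Let $\Omega$ be the sum of the entrywise absolute values $|T_0|$, $|T_1|$ and the tridiagonal matrix of ones. Define matrices indexed by $V=\mathbb N\sqcup\mathbb N$ by
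$$\mathsf A-1=\begin{pmatrix}3&9\Omega+T_0\\2&6\Omega+T_0\end{pmatrix}=\begin{pmatrix}3&1\\2&1\end{pmatrix}\begin{pmatrix}1&0\\0&T_0\end{pmatrix}\begin{pmatrix}1&3\Omega\\0&1\end{pmatrix},$$
$$\mathsf B-1=\begin{pmatrix}1&2\Omega\\1&2\Omega+T_1\end{pmatrix}=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&0\\0&T_1\end{pmatrix}\begin{pmatrix}1&2\Omega\\0&1\end{pmatrix}.$$
The outer factors are invertible. So $\mathsf A-1$ and $\mathsf B-1$ are injective, with cokernels $G_0$ and $G_1$. The matrix $\mathsf A$ is row-finite and irreducible, with diagonal entries at least $3$. For each $v,w$, either $\mathsf A_{vw}=\mathsf B_{vw}=0$ or $0<\mathsf B_{vw}<\mathsf A_{vw}$.

**The groupoid.** Form the graph with edges $e=(v,w,i)$ from $v$ to $w$, for $0\le i<\mathsf A_{vw}$. Let $X$ be its space of infinite paths, and $X_v$ the compact open set of paths starting at $v$. For $m\in\mathbb Z$ write
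$$m\mathsf B_{vw}+i=m_e\mathsf A_{vw}+i',\qquad0\le i'<\mathsf A_{vw},\tag{6.1}$$
and put $m\cdot e=(v,w,i')$. The rule $m\cdot(ex)=(m\cdot e)(m_e\cdot x)$ defines an action of $\mathbb Z$ on $X$. If $m\ne0$ fixes $e$, then $0<|m_e|<|m|$. Hence the action on $X$ is free.

The Katsura–Exel–Pardo groupoid ([EP]; see also [NO, §3]) can therefore be written as
$$\mathcal K=\{(\alpha(m\cdot x),\,|\alpha|-|\beta|,\,\beta x)\}\subseteq X\times\mathbb Z\times X,$$
where $\alpha,\beta$ are finite paths ending at the start of $x$. Fixing $(\alpha,m,\beta)$ gives a basic compact open bisection. The middle coordinate $c$ is a continuous cocycle, and it is nonzero on every isotropy arrow that is not a unit.

The groupoid $\mathcal K$ is minimal because $\mathsf A$ is irreducible. A basic bisection with $c\ne0$ changes the length of the common initial segment of two distinct paths, so it fixes at most one point. Thus only countably many points have nontrivial isotropy, and $\mathcal K$ is topologically principal. Inserting a loop maps any cylinder onto a proper subcylinder, so $\mathcal K$ is locally contracting. Hence $C_r^*(\mathcal K)$ is simple and purely infinite [AD, Proposition 2.4].

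**Its invariants.** Let $\mathcal N$ be the skew product of $\mathcal K$ by $c$, with unit space $X\times\mathbb Z$. Let
$$\mathcal Q=\{(\alpha,m,\beta)\}=\bigsqcup_vM_{\Pi_v}\times\mathbb Z,$$
where $\Pi_v$ is the set of finite paths ending at $v$. The formula
$$\pi\bigl(\alpha(m\cdot e),m_e,\beta e\bigr)=(\alpha,m,\beta)$$
defines an injective morphism $\mathcal Q\to\mathcal Q$. It is well defined because (6.1) recovers $m$ from $m_e$, $i$ and $i'$.

The limit of $\mathcal Q\to\mathcal Q\to\cdots$ is $\mathcal N$. Indeed, an element of $\mathcal U_n$ is a triple $(\alpha,m,\beta)$ together with an infinite path $x$. It corresponds to the arrow from $(\beta x,n-|\beta|)$ to $(\alpha(m\cdot x),n-|\alpha|)$.

We have $h_0(\mathcal Q)=h_1(\mathcal Q)=\mathbb Z^{(V)}$, and the other homology groups vanish. The morphism induces $\mathsf A$ on $h_0$. It sends the $v$-th generator of $h_1$ to the vector whose $w$-th entry is the sum of the integers $m_e$, for $m=1$, over all edges $e$ from $v$ to $w$. Summing (6.1) over $i$ shows that this entry is $\mathsf B_{vw}$. By Lemma 2.2,
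$$h_0(\mathcal N)=\varinjlim(\mathbb Z^{(V)},\mathsf A),\qquad h_1(\mathcal N)=\varinjlim(\mathbb Z^{(V)},\mathsf B),$$
and $\mathcal N$ has no other homology. Translation $t$ by $-1$ acts on these two limits as $\mathsf A$ and $\mathsf B$.

There is an exact sequence
$$\cdots\to h_n(\mathcal N)\xrightarrow{1-t_*}h_n(\mathcal N)\to h_n(\mathcal K)\to h_{n-1}(\mathcal N)\to\cdots.$$
For $H$ it comes from the short exact sequences
$$0\to C_c(\mathcal K^{(i)}\times\mathbb Z,\mathbb Z)\xrightarrow{1-t}C_c(\mathcal K^{(i)}\times\mathbb Z,\mathbb Z)\to C_c(\mathcal K^{(i)},\mathbb Z)\to0.$$
For $K$ it is the Pimsner–Voiculescu sequence of $C^*(\mathcal N)\rtimes\mathbb Z\cong C^*(\mathcal K\times M_{\mathbb Z})$. This isomorphism also shows that $\mathcal K$ is amenable.

The maps $1-\mathsf A$ and $1-\mathsf B$ remain injective in the limit, and their cokernels are unchanged. So in both theories
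$$h_0(\mathcal K)=\operatorname{coker}(1-\mathsf A)=G_0,\qquad h_1(\mathcal K)=\operatorname{coker}(1-\mathsf B)=G_1,$$
with $[X_v]$ represented by $\mathbf e_v$. The other homology groups vanish.

**The unit.** We have
$$-[X_v]=(\mathsf A_{vv}-2)[X_v]+\sum_{w\ne v}\mathsf A_{vw}[X_w].$$
So every element of $G_0$ is a nonempty sum of classes $[X_v]$. It is therefore the class, in both theories, of a nonempty compact open subset of $X\times\mathbb N$. The reduction of $\mathcal K\times M_{\mathbb N}$ to such a set of class $u$ is admissible, by Lemma 2.1(e). ∎

**Lemma 6.2.** *Let $\mathcal G$ be admissible and let $Q\subseteq\mathcal G$ be compact. There are an admissible groupoid $\mathcal G'$ and a unital injective morphism $(\mathcal D,\pi):\mathcal G\to\mathcal G'$, inducing isomorphisms on $H_*$ and $K_*$, such that every isotropy arrow in $\pi^{-1}(Q)$ is a unit.*

*Proof.* The set $c(Q)$ is finite. Choose a homomorphism $\mathbb Z^d\to\mathbb Z$ that vanishes nowhere on $c(Q)\setminus\{0\}$, and let $c_1$ be its composite with $c$. Choose a positive integer $k$ with $|c_1|<k$ on $Q$. Put $R_+=\mathbb Z/(k+1)$ and $R_-=\mathbb Z/k$.

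Take the groupoid $\mathcal K$ of the previous proof for the groups $\mathbb Z$ and $0$. Choose nonempty compact open sets $W_\pm\subseteq X\times\mathbb N$ of classes $\pm1$. Let $\mathcal O$ be the reduction of $\mathcal K\times M_{\mathbb N}\times M_{R_+\sqcup R_-}$ to
$$(W_+\times R_+)\sqcup(W_-\times R_-).$$
Its unit has class $(k+1)-k=1$, so $\mathcal O$ is admissible for $(\mathbb Z,1,0)$.

Put $\mathcal G'=\mathcal G\times\mathcal O$. By the Künneth theorems ([M2, Theorem 2.4] and [Bl, §23.1]), the map $x\mapsto x\times[1]$ is an isomorphism $h_*(\mathcal G)\to h_*(\mathcal G')$. With the product cocycle, $\mathcal G'$ is admissible. Define
$$\mathcal D=\bigl\{\bigl(g,w,(i+c_1(g),i)\bigr):g\in\mathcal G,\ w\in W_\pm,\ i\in R_\pm\bigr\},$$
with matching signs, and let $\pi$ be the projection to $g$. This is a unital injective morphism.

If such an arrow is isotropy and $g\in Q$, then $g$ is isotropy and $|R_\pm|$ divides $c_1(g)$. Hence $c_1(g)=0$, so $c(g)=0$, so the arrow is a unit.

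It remains to compute the induced map. For $R=R_\pm$, let $\phi:\mathcal G\to\mathcal G\times M_R$ be the morphism with domain $\{(g,(i+c_1(g),i))\}$, and let $\iota:\mathcal G\to\mathcal G\times M_R$ be a corner inclusion. We claim that $\phi_*=|R|\,\iota_*$.

For $H$, summation over the fibres of $\mathcal G\times M_R\to\mathcal G$ induces the inverse of $\iota_*$. Its composite with $\phi$ is multiplication by $|R|$ on chains.

For $K$, the \*-homomorphism of $\phi$ is
$$f\mapsto\sum_nf|_{c_1^{-1}(n)}\otimes U^n,$$
where $U$ is the cyclic shift matrix. This formula defines a \*-homomorphism for every unitary matrix $U$, and it depends point-norm continuously on $U$. Joining $U$ to $1$ proves the claim.

Our morphism is the sum, over both signs, of $\phi$ followed by the morphism $\mathcal G\times M_{R_\pm}\to\mathcal G'$ with domain $\mathcal G\times W_\pm\times M_{R_\pm}$. It therefore induces
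$$x\mapsto(k+1)\,x\times[W_+]+k\,x\times[W_-]=x\times[1],$$
which is an isomorphism. ∎

**Proof of part (2).** Let $\mathcal G_0$ be admissible for $(K_0(A),[1],K_1(A))$. Given $\mathcal G_n$, fix an increasing exhaustion $(Q_{n,i})_i$ of it by compact sets. Let $Q_n\subseteq\mathcal G_n$ be the union of the preimages of the sets $Q_{m,n}$ for $m\le n$. It is compact by properness. Apply Lemma 6.2 to $Q_n$ to obtain $\mathcal G_n\to\mathcal G_{n+1}$. Let $\mathcal G$ be the limit.

Let $g=(g_n)$ be an isotropy arrow of $\mathcal G$. Each $g_n$ is isotropy, and $g_n\in Q_n$ for all large $n$. Thus $g_{n+1}$ is a unit for all large $n$, so $g$ is a unit. Hence $\mathcal G$ is principal.

By Lemma 2.2, $\mathcal G$ is amenable,
$$(h_0(\mathcal G),[1],h_1(\mathcal G))\cong(K_0(A),[1],K_1(A))$$
in both theories, and the other homology groups vanish. The algebra $C^*(\mathcal G)$ is a limit of unital Kirchberg algebras, so it is a Kirchberg algebra. It satisfies the UCT by [Tu]. The classification theorem gives $C^*(\mathcal G)\cong A$.

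In particular $\mathcal G$ is minimal. There are no traces, hence no invariant probability measures, so $\mathcal G$ is HK-good. Its unit space is compact, metrizable and totally disconnected. An isolated unit would give a minimal projection in $A$, so the unit space is the Cantor set. ∎

## References

[AD] C. Anantharaman-Delaroche, *Purely infinite C\*-algebras arising from dynamical systems*, Bull. Soc. Math. France 125 (1997).

[BL] S. Barlak, X. Li, *Cartan subalgebras and the UCT problem, II*, arXiv:1704.04939.

[Bl] B. Blackadar, *K-theory for operator algebras*, 2nd ed., Cambridge, 1998.

[BDGW] C. Bönicke, C. Dell'Aiera, J. Gabe, R. Willett, *Dynamic asymptotic dimension and Matui's HK conjecture*, arXiv:2104.05885.

[Br] G. Bredon, *Sheaf theory*, 2nd ed., Springer, 1997, Chapter II.

[CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras*, arXiv:2307.06480.

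[CM] M. Crainic, I. Moerdijk, *A homology theory for étale groupoids*, J. Reine Angew. Math. 521 (2000).

[DW] R. Deeley, R. Willett, *A trace pairing and Elliott invariant for groupoid homology*, arXiv:2509.03759.

[Ef] E. Effros, *Dimensions and C\*-algebras*, CBMS Regional Conference Series 46, 1981.

[El] G. Elliott, *An invariant for simple C\*-algebras*, in Canadian Mathematical Society 1945–1995, Vol. 3, 1996.

[EP] R. Exel, E. Pardo, *Self-similar graphs, a unified treatment of Katsura and Nekrashevych C\*-algebras*, arXiv:1409.1107.

[ES] S. Evington, P. Sibbel, *Every classifiable simple C\*-algebra has a C\*-diagonal*, arXiv:2611.04648.

[ES2] S. Evington, P. Sibbel, *C\*-diagonals with Cantor spectrum in Cuntz algebras*.

[IR] N. Ivanov, A. Raad, *Every classifiable stably finite C\*-algebra has an untwisted étale groupoid model*, arXiv:2611.16079.

[Ka] T. Katsura, *A construction of actions on Kirchberg algebras which induce given actions on their K-groups*, arXiv:math/0608093.

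[Li] X. Li, *Every classifiable simple C\*-algebra has a Cartan subalgebra*, Invent. Math. 219 (2020).

[M1] H. Matui, *Homology and topological full groups of étale groupoids on totally disconnected spaces*, Proc. London Math. Soc. 104 (2012).

[M2] H. Matui, *Étale groupoids arising from products of shifts of finite type*, Adv. Math. 303 (2016).

[NO] P. Nyland, E. Ortega, *Katsura–Exel–Pardo groupoids and the AH conjecture*, arXiv:2007.06638.

[Or] E. Ortega, *Homology of the Katsura–Exel–Pardo groupoid*, arXiv:1806.09297.

[PG] *A principal groupoid model for Kirchberg algebras*, arXiv:2612.15759.

[Si] A. Sims, *Hausdorff étale groupoids and their C\*-algebras*, in Operator algebras and dynamics, Birkhäuser, 2020.

[SW] P. Sibbel, W. Winter, *A Cantor spectrum diagonal in $\mathcal O_2$*, 2024.

[Tu] J.-L. Tu, *La conjecture de Baum–Connes pour les feuilletages moyennables*, K-Theory 17 (1999).

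[Wi] W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).

[WZ] W. Winter, J. Zacharias, *The nuclear dimension of C\*-algebras*, Adv. Math. 224 (2010).
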